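\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}
\title[Hyperbolic manifolds without cusp forms in a window]
{Hyperbolic manifolds with cusps and no cusp forms below a given energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $3\le n\le 8$ and every $\Lambda$, we construct noncompact orientable hyperbolic $n$-manifolds of finite volume which carry no cusp form with eigenvalue at most $\Lambda$. Thus the disappearance of cusp forms, predicted by Phillips and Sarnak for generic surfaces, takes place on arbitrarily long spectral intervals for rigid lattices. This includes dimensions in which there is neither a deformation theory nor Dehn filling. The manifolds are obtained from a periodic one by inserting sparse, randomly placed pieces. The main analytic tool is a stable uniqueness theorem of Rellich type, derived from the branching of the Floquet operator of an unwrapped cusp.
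\end{abstract}

\section{Introduction}

Let $M$ be a noncompact hyperbolic $n$-manifold of finite volume. The spectral side of the Selberg trace formula for $M$ consists of a sum over eigenvalues and an integral formed from the scattering operator. The Selberg zeta functions accordingly have two kinds of nontrivial zeros. This was shown by Gangolli and Warner \cite{GW} for the Laplacian, and by Park \cite{P} for the Dirac operator, whose eta invariant and determinant he expressed through these zeta functions. The trace formula controls only the total of the two contributions. It leaves open whether the eigenvalues embedded in the continuous spectrum have to be there at all.

We study this question for the Laplacian $\Delta\ge0$ on functions. A \emph{cusp form} is a nonzero $L^2$ eigenfunction whose constant term vanishes in every cusp. Every $L^2$ eigenfunction with eigenvalue in the continuous spectrum $[(n-1)^2/4,\infty)$ is a cusp form.

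For congruence quotients, cusp forms satisfy Weyl's law, by work of Selberg for surfaces and of Reznikov \cite{R} in rank one. Phillips and Sarnak \cite{PS1} discovered that cusp forms on a surface dissolve under deformation unless a certain $L$-value vanishes. They were led to conjecture that an abundance of cusp forms is special to arithmetic groups; see \cite{S1}, \cite{S2}. Under hypotheses on multiplicities, results in this direction were obtained in \cite{PS2}, \cite{Wo}, \cite{L}. Hillairet and Judge \cite{HJ} proved unconditionally that a generic hyperbolic triangle with a cusp has no embedded Neumann eigenvalues, and Colin de Verdi\`ere \cite{CdV} treated generic metrics of variable curvature.

All these results depend on a continuous parameter. For $n\ge3$ the hyperbolic metric has none, by Mostow--Prasad rigidity. For $n\ge4$ there are only finitely many manifolds of bounded volume \cite{Wa}, so that even a discrete substitute such as Dehn filling is not available. We have found no result in the literature which excludes a universal upper bound for the first cuspidal eigenvalue in any of these dimensions. Our main theorem is the following.

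\begin{thm}\label{t:main}
Let $3\le n\le 8$ and $\Lambda>0$. There are infinitely many noncompact, connected, orientable hyperbolic $n$-manifolds of finite volume which have no cusp form with eigenvalue in $[0,\Lambda]$.
\end{thm}

By the spectral decomposition in terms of Eisenstein series, this has the following consequence.

\begin{cor}
For these manifolds and $\Lambda>(n-1)^2/4$, the spectrum of $\Delta$ in $[(n-1)^2/4,\Lambda]$ is purely absolutely continuous. In this interval the spectral side of the trace formula comes from scattering alone.
\end{cor}

Let us describe the proof. Put $d=n-1$. We start with a $\bZ^d$-periodic hyperbolic orbifold $X$ in which exactly one cusp is unwrapped to a horoball, while the other cusps are repeated periodically. The Floquet operator of $X$ is branched along a complex quadric through the trivial quasi-momentum. We deduce that $X$ has no cuspidal Floquet waves outside a null set of quasi-momenta. We also deduce that a compactly supported source which is invisible from all the repeated cusps does not radiate at all. We then pass to a finite quotient of $X$ and attach pieces from another commensurability class at a sparse set of places, which we call defects. An isolated defect cannot be crossed by a cuspidal wave. The remaining danger is a wave which is much smaller at every defect than nearby. This is excluded by a stable form of the uniqueness theorem, together with a random choice of the defects.

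Several ideas come from earlier work. The gluing is that of Gromov and Piatetski-Shapiro \cite{GPS}. Kuchment and Vainberg \cite{KV} used analytic continuation in the quasi-momentum to exclude embedded eigenvalues of locally perturbed periodic operators. They need irreducibility of the Fermi surface, and the branching at the cusp takes its place here. The singular behaviour of a cusp at the trivial character was studied for surfaces in \cite{PS2}.

The manifolds in Theorem \ref{t:main} depend on $\Lambda$. We do not prove that Weyl's law fails for the cusp forms of one fixed manifold, and we do not treat the Dirac operator. The restriction $n\le8$ enters only through the existence of a right-angled polytope.

The paper is organized as follows. In Section \ref{s:geom} we construct the periodic orbifold and the defects. In Section \ref{s:floq} we study the Floquet operators. Section \ref{s:rel} contains the uniqueness theorem. In Section \ref{s:rand} we choose the positions of the defects, and in Section \ref{s:proof} we prove Theorem \ref{t:main}.

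\section{A periodic orbifold and its defects}\label{s:geom}

Let $\cL=\bZ^{n+1}$ with the form $\langle x,x\rangle=-x_0^2+x_1^2+\dots+x_n^2$. We use two known results.

\begin{itemize}
\item For $3\le n\le8$ there is a right-angled polytope of finite volume in $\bH^n$ which has an ideal vertex, and whose facets have normal vectors $v\in\cL$ with $\langle v,v\rangle=1$; see \cite{PV}, \cite{ERT}.
\item In the orthogonal group of an integral quadratic form of signature $(n,1)$, every geometrically finite subgroup is an intersection of subgroups of finite index \cite{BHW}.
\end{itemize}

Let $W$ be the reflection group of the polytope. Its elements are congruent to $1$ modulo $2$. Hence its image $G$ under reduction modulo $4$ is an elementary abelian $2$-group. We write $\omega:W\to G$ for the reduction. Its kernel is torsion free, and the determinant factors through $G$.

We use the upper half space $\{(x,y):x\in\bR^d,\ y>0\}$ with an ideal vertex at $\infty$. Let $\cP$ be the union of the images of the polytope under the stabilizer of $\infty$ in $W$. It is a right-angled polyhedron, namely the region above a periodic, locally finite family of hemispheres. Its facets have finite volume, and its closure meets $\bR^d$ in a discrete set of ideal vertices. We regard $\cP$ as an orbifold whose facets are mirrors.

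Fix a facet $F$ of $\cP$, with hyperplane $\Pi$, unit normal $v$ and reflection $r$. Let $W_F$ be the group generated by the reflections in the facets adjacent to $F$. It fixes $v$ and acts on $\Pi$ with fundamental domain $F$.

\begin{prop}\label{p:piece}
There are a lattice $\G_B$ in the isometry group of $\bH^n$ and a homomorphism $\omega:\G_B\to G$, compatible with determinants and with torsion free kernel, such that:
\begin{enumerate}
\item the stabilizer of $\Pi$ in $\G_B$ is $W_F\times\langle r\rangle$, the two homomorphisms $\omega$ agree on it, and distinct $\G_B$-translates of $\Pi$ are disjoint;
\item the stabilizer of some cusp of $\G_B$ is contained in $\ker\omega$;
\item if the hyperplane of a facet of $\cP$ is disjoint from $\Pi$, then the reflection in it does not commensurate $\G_B$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\cL=\cL_0\oplus\bZ v$ with $\cL_0=\cL\cap v^\perp$. Put $v'=\sqrt2\,v$ and $\cL'=\cL_0\oplus\bZ v'$. Let $\G'$ be the group of isometries of $\bH^n$ preserving $\cL'$. It is a nonuniform lattice, and we denote its principal congruence subgroups by $\G'(m)$. For $4\mid m$ put
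\[
\G_m=(W_F\times\langle r\rangle)\cdot\G'(m).
\]
The isomorphism $\cL\to\cL'$ which fixes $\cL_0$ and sends $v$ to $v'$ commutes with $W_F\times\langle r\rangle$. So reduction modulo $4$ gives a homomorphism $\omega:\G_m\to G$ extending the given one, with kernel in the torsion free group $\G'(4)$. For $\gamma\in\G_m$ we have $\gamma v'\equiv\pm v'$ modulo $m$. Therefore $|\langle\gamma v',v'\rangle|\ge2$, and $\gamma\Pi$ is equal to $\Pi$ or disjoint from it.

Choose a primitive null vector $e\in\cL'$ with $\langle e,v'\rangle\ne0$ such that only the identity of $\G'$ fixes both $e$ and $v'$. This is possible because such an element fixes the orthogonal projection of the cusp point $e$ to $\Pi$, and cusp points are dense. Let $S$ be the stabilizer of $e$ in $\G'$. The subgroup $S_0=S\cap\G'(4)$ has finite index and consists of translations.

If $\gamma\in S\cap\G_m$ and $m>2|\langle e,v'\rangle|$, pairing with $e$ shows that $\gamma v'\equiv v'$ modulo $m$. On each coset of $S_0$, the map $\gamma\mapsto\gamma v'-v'\in\cL'/\bZ e$ is an affine map of free abelian groups. If it has a zero modulo every $m$, it has a zero. Then $\gamma v'=v'+je$, comparison of norms gives $j=0$, and so $\gamma=1$. Hence for a suitable $m$ we have $S\cap\G_m\subset S_0$.

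The group $W_F\times\langle r\rangle$ has finite index in the stabilizer of $\Pi$ in $\G_m$. By \cite{BHW}, there is a subgroup $\G_B\subset\G_m$ of finite index in which it is the full stabilizer. This proves (1) and (2).

An isometry commensurating $\G'$ is a scalar multiple of a rational matrix with respect to $\cL'$. If it is a reflection, its normal line is therefore rational for $\cL'$. The normal vector in (3) is $w+kv=w+(k/\sqrt2)v'$ with $0\ne w\in\cL_0$ and $0\ne k\in\bZ$. It does not span a rational line.
\end{proof}

Let $B$ be the orbifold $\G_B\backslash\bH^n$ in which the mirror $\Pi/W_F$ is regarded as a totally geodesic boundary. This boundary is isometric to the reflection orbifold $F$. We can therefore \emph{attach $B$ to $\cP$ along $F$}, in place of the mirror $F$. The same can be done along any translate of $F$ by a translation in $\ker\omega$. The cusp in Proposition \ref{p:piece}(2) does not meet the boundary of $B$, since its stabilizer contains no reflection.

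Choose two such translates $F_0$, $F_1$ and a lattice of translations in $\ker\omega$. We identify this lattice with $\bZ^d$ by a linear change of the variable $x$. We make these choices so sparse that the closed Euclidean half balls concentric with $F+j$, $F_0+j$, $F_1+j$ $(j\in\bZ^d)$, and of twice their radius, are pairwise disjoint. Now we define three orbifolds.

\begin{itemize}
\item $X$ is $\cP$ with a copy of $B$ attached along each $F_0+j$, $j\in\bZ^d$.
\item $X^+$ is $X$ with one more copy of $B$ attached along $F$.
\item For $\Xi\subset(\bZ/N)^d$, the orbifold $X_N(\Xi)$ is $X_N=X/N\bZ^d$ with a copy of $B$ attached along $F+p$ for each $p\in\Xi$.
\end{itemize}

The orbifold $X_N(\Xi)$ is complete and has finite volume. Its fundamental group is an amalgam of a subgroup of $W$ with copies of a subgroup of $\G_B$. The homomorphisms $\omega$ agree on the edge groups, so they define a homomorphism from the amalgam to $G$. Finite subgroups are conjugate into vertex groups, so the kernel is torsion free. It is also orientation preserving. Let $M_N(\Xi)$ be the corresponding covering manifold. We shall prove that for infinitely many $N$ there is a set $\Xi$ such that $M_N(\Xi)$ has no cusp form with eigenvalue in $[0,\Lambda]$.

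Cusp forms decompose under the characters $\chi:G\to\{\pm1\}$. From now on, a \emph{function} on one of our orbifolds means a $\chi$-equivariant function on its $G$-cover, for a given $\chi$. Thus a smooth function is even or odd across each mirror. We shall often use that solutions of $\Delta u=\lambda u$ are real analytic.

We finish with some notation near the defect $F$. Let $R$ be the Euclidean radius of $\Pi$, and let $\cD(s)$ be the part of $\cP$ within Euclidean distance $s$ of the centre of $\Pi$. Choose $R<R_1<R_2<R_3<2R$ such that no ideal vertex has distance in $(R,R_3]$ from the centre. The closure $\cC$ of $\cD(R_2)\setminus\cD(R_1)$ is then compact. Let $\psi$ be a smooth $G$-invariant cutoff which is $0$ on $\cD(R_1)$ and on the copy of $B$ attached along $F$, and is $1$ elsewhere outside $\cD(R_2)$. Put
\[
K=B\cup\cD(R_3)\cup K_0\subset X^+ .
\]
Here $K_0\subset\cP$ is compact and convex, its interior meets $\cD(R_3)$, and it contains an open piece of $F_1$. The frontier of $K$ is compact. Let $K'$ be the union of $K$ with a compact neighbourhood of its frontier. Let $O$ be a small ball in the interior of $K_0$ on which $\psi=1$.

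\section{Floquet operators}\label{s:floq}

The orbifold $X/\bZ^d$ has one cusp $\mathfrak a$ coming from $\infty$. Its other cusps, which we call \emph{small}, lift isomorphically to $X$. Let $\kappa$ be the number of small cusps on which $\chi$ is trivial. By Proposition \ref{p:piece}(2),
\begin{equation}\label{e:kappa}
\kappa\ge1\qquad\text{for every }\chi .
\end{equation}
Every cusp has a metric $y^{-2}(dy^2+\text{flat})$. Let $X^Y$ be $X$ truncated at $y=Y$ in all cusps. We take $Y$ so large that $\cC$, $K_0$ and the closure of $K'\setminus K$ lie in its interior.

For $\theta\in\bC^d$ we consider functions on $X^Y$ with $v(\cdot+j)=e^{ij\cdot\theta}v$ for $j\in\bZ^d$. Fix a smooth map $\Phi:X\to\bR^d$ with $\Phi(\cdot+j)=\Phi+j$, equal to $x$ on $\mathfrak a$ and locally constant on the small cusps. Multiplication by $e^{-i\theta\cdot\Phi}$ identifies these functions with functions on the compact orbifold $X^Y/\bZ^d$. Norms and holomorphic dependence on $\theta$ refer to this identification.

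In each cusp we expand in eigenfunctions of the flat Laplacian of the cross section, which we call modes. In $\mathfrak a$ the modes are $e^{i\xi\cdot x}$ with $\xi\in\theta+2\pi\bZ^d$. Their eigenvalues are $Q(\xi)$, where $Q$ is a positive definite quadratic form. The small cusps together have $\kappa$ modes of eigenvalue zero. For a mode of eigenvalue $\mu>0$, the decaying solution of $\Delta v=\lambda v$ has the profile
\[
k_\mu(y)=y^{d/2}K_\nu(\sqrt\mu\,y),\qquad \nu^2=d^2/4-\lambda .
\]
It is real for real $\lambda$ and entire in $\lambda$. The \emph{decay condition} on this mode is the vanishing at $y=Y$ of its Wronskian with $k_\mu$. For $k\in\bZ^d$, let $C_kv\in\bC^2$ be the value and the $y$-derivative at $y=Y$ of the mode $\xi=\theta+2\pi k$ in $\mathfrak a$.

Put $\Theta=\bR^d\setminus2\pi\bZ^d$. This set is connected because $d\ge2$. We define three operators on $H^2(X^Y/\bZ^d)$. Each sends $v$ to $(\Delta-\lambda)v$ together with a list of boundary values.

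\begin{itemize}
\item $P(\theta,\lambda)$, for $\theta$ near $\Theta$, records the decay conditions on all nonzero modes, and both Cauchy data of the $\kappa$ zero modes.
\item $P^\dagger(\theta,\lambda)$, for $\theta$ near $\Theta$, records only the decay conditions.
\item $P^\flat(\theta,\lambda)$, for $\theta$ in a small ball $\mathfrak B\subset\bC^d$ about $0$, is $P$ with the condition on the mode $\xi=\theta$ omitted.
\end{itemize}

For all but finitely many modes we divide the Wronskian by $k_\mu(Y)$, and we take boundary values in $H^{1/2}$. The choice of this finite set affects neither the kernels nor the equations with zero boundary data.

Locally uniformly in $(\theta,\lambda)$ we have $-k_\mu'(Y)/k_\mu(Y)=\sqrt\mu+O(1)$, and $\sqrt{Q(\theta+2\pi k)}=\sqrt{Q(2\pi k)}+O(1)$. Suppose that exactly one condition is imposed on each mode. Then the boundary operator differs by a lower order term from $\partial_y$ plus the square root of the flat Laplacian. This condition is elliptic and is homotopic through elliptic conditions to the Neumann condition. Hence the three operators are holomorphic Fredholm families in $(\theta,\lambda)$, and $P^\dagger$ has index $\kappa$.

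Recall that the kernel of a holomorphic Fredholm family over a connected manifold has constant dimension outside a proper analytic subset, and forms a holomorphic vector bundle there. Such a subset of a domain in $\bC^d$ does not disconnect it, and meets $\bR^d$ in a null set.

The operator $P^\flat$ is single valued on $\mathfrak B$, but the omitted condition is not. Let $\mathcal K(\theta)\subset\bC^2$ be the line spanned by the Cauchy data of $k_{Q(\theta)}$. It continues analytically along all paths in $\mathfrak B\setminus\{Q=0\}$. There are loops along which $Q$ winds once around $0$, and
\begin{equation}\label{e:mono}
K_\nu(e^{i\pi}z)=e^{-i\pi\nu}K_\nu(z)-i\pi I_\nu(z).
\end{equation}
The functions $I_\nu$ and $K_\nu$ are linearly independent for every $\nu$. So continuation along such a loop replaces $\mathcal K(\theta)$ by a different line.

\begin{prop}\label{p:generic}
Let $\lambda\in\bR$. Then $P(\theta,\lambda)$ is injective for almost every $\theta\in\Theta$, and $P^\flat(\theta,\lambda)$ is injective for almost every real $\theta\in\mathfrak B$.
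\end{prop}

\begin{proof}
Let $A$ be $P$ or $P^\dagger$. We first show that if $C_0$ vanishes on $\ker A(\theta)$ for a set of $\theta$ of positive measure, then $\ker A(\theta)=0$ almost everywhere. Indeed, $A$ and $(A,C_0)$ then have the same generic kernel dimension. Since $\Theta$ is connected, $C_0$ vanishes on $\ker A(\theta)$ for almost every $\theta\in\Theta$. The kernel depends only on $\theta$ modulo $2\pi\bZ^d$, and $C_0$ at $\theta+2\pi k$ is $C_k$ at $\theta$. Thus for almost every $\theta$, all $C_k$ vanish on the kernel. Its elements then vanish in $\mathfrak a$, and hence identically.

By \eqref{e:kappa}, $\ker P^\dagger(\theta)$ is never zero. So for almost every real $\theta\in\mathfrak B$ it contains an element $w$ with $C_0w\ne0$. Let $v\in\ker P^\flat(\theta)$, and apply Green's formula to $v$ and $\bar w$. All boundary terms vanish except the Wronskian of the mode $\xi=\theta$. Therefore
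\[
C_0\big(\ker P^\flat(\theta)\big)\subset\mathcal K(\theta)\qquad\text{for almost every real }\theta\in\mathfrak B .
\]
If the left side were generically nonzero, it would be a single valued holomorphic family of lines on the complement of a proper analytic subset of $\mathfrak B$, continuing $\mathcal K$. This contradicts \eqref{e:mono}. Hence $C_0$ vanishes on $\ker P^\flat(\theta)$ for almost every real $\theta\in\mathfrak B$. For these $\theta$ we have $\ker P^\flat(\theta)=\ker P(\theta)$, and the first paragraph finishes the proof.
\end{proof}

The next proposition records the uniform estimates which follow from this. The notation $\lesssim$ allows constants depending on $X$ and $\Lambda$.

\begin{prop}\label{p:atlas}
There are $k_0$, $\sigma>0$ and a finite cover of $[-\pi,\pi]^d\times[0,\Lambda]$ by compact boxes $U_\alpha$ with the following properties. Near $U_\alpha$ one of the families $P$, $P^\flat$ is defined; call it $P_\alpha$, and put $A_\alpha=(P_\alpha,(C_k)_{|k|\le k_0})$. There is a holomorphic function $\delta_\alpha$ near $U_\alpha$ such that on $U_\alpha$
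\begin{equation}\label{e:est}
\|v\|\lesssim\|A_\alpha v\|,\qquad
\|v\|\lesssim\|P_\alpha v\|+\|v\|_{L^2(O)},\qquad
|\delta_\alpha|\,\|v\|\lesssim\|P_\alpha v\| .
\end{equation}
Moreover, on a slightly larger box, the set $\{\theta:|\delta_\alpha(\theta,\lambda)|<\varepsilon\}$ has measure $\lesssim\varepsilon^\sigma$ for each $\lambda$ and $\varepsilon$.
\end{prop}

\begin{proof}
By compactness it suffices to work near one point $(\theta_0,\lambda_0)$. We take $P_\alpha=P^\flat$ if $\theta_0=0$, and $P_\alpha=P$ otherwise. The kernel of $P_\alpha(\theta_0,\lambda_0)$ has finite dimension. By analyticity, no nonzero element of it vanishes on $O$ or is annihilated by all $C_k$. This gives the first two estimates at $(\theta_0,\lambda_0)$ for large $k_0$, and they persist nearby.

Lyapunov--Schmidt reduction replaces $P_\alpha$ by a holomorphic matrix with the same kernel dimension. By Proposition \ref{p:generic}, it has a minor $\delta_\alpha$, of size equal to the number of columns, with $\delta_\alpha(\cdot,\lambda_0)\not\equiv0$. Cramer's rule gives the third estimate. After a real linear change of $\theta$, the Weierstrass preparation theorem writes $\delta_\alpha$ as a unit times a monic polynomial in $\theta_1$, of some degree $l$. This gives the measure estimate with $\sigma=1/l$ when $l\ge1$; the case $l=0$ is trivial.
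\end{proof}

\section{A stable uniqueness theorem}\label{s:rel}

For $f\in L^2(X)$ supported in $\cC$, put $\hat f(\theta)=\sum_{j\in\bZ^d}e^{-ij\cdot\theta}f(\cdot+j)$. This is an entire function of $\theta$. In this section we fix sequences $\lambda_i\to\lambda_0$ in $[0,\Lambda]$ and $N_i\to\infty$, and a bounded sequence $f_i$ of such sources. We call a sequence \emph{negligible} if it is $O(N_i^{-a})$ for every $a$.

Let $A(\theta,\lambda)$ be a holomorphic Fredholm family which consists of $\Delta-\lambda$ and some boundary values. We say that $(f_i)$ is \emph{$A$-solvable} on a set $S$ if
\[
\sup_{\theta\in S}\ \operatorname{dist}\big((\hat f_i(\theta),0),\ \ran A(\theta,\lambda_i)\big)
\]
is negligible.

\begin{lem}\label{l:prop}
Let $A$ be defined for $\theta$ in a connected complex manifold $\Omega$ which is spread over $\bC^d$ by a local biholomorphism. Let $\Omega'$ be the set where $A(\theta,\lambda_0)$ is injective. If $(f_i)$ is $A$-solvable on a nonempty open subset of the real points of $\Omega'$, then it is $A$-solvable on every compact subset of $\Omega'$.
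\end{lem}

\begin{proof}
Near a point of $\Omega'\times\{\lambda_0\}$, the annihilator of $\ran A$ has a holomorphic basis $\ell_1,\dots,\ell_q$. The distance in question is comparable to $\sum_s|\ell_s(\theta,\lambda_i)(\hat f_i(\theta),0)|$. The functions inside the absolute values are holomorphic in $\theta$, and are bounded uniformly in $i$.

Suppose that a holomorphic function on a polydisc is bounded by $1$, and by $\varepsilon$ on a real cube. By the two constants theorem in each variable, it is bounded by $\varepsilon^c$ on a given compact subset, with $c>0$ independent of the function. A fixed positive power of a negligible sequence is negligible. Since $\Omega'$ is connected, finitely many such steps prove the lemma.
\end{proof}

\begin{prop}\label{p:rellich}
Suppose that $(f_i)$ is $P$-solvable on a nonempty open subset of $\Theta$ on which $P(\theta,\lambda_0)$ is injective.
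\begin{enumerate}
\item If $\theta\in\Theta$ and $P(\theta,\lambda_0)$ is injective, then for every $k_1$ the sequence $(f_i)$ is $(P,(C_k)_{|k|\le k_1})$-solvable near $\theta$.
\item If $U_\alpha$ meets $\{\lambda=\lambda_0\}$, then $(f_i)$ is $A_\alpha$-solvable on the projection of $U_\alpha$ to $\bR^d$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{p:generic}, we can choose a real point $\theta^1\in\mathfrak B\setminus\{0\}$ at which $P^\flat(\theta^1,\lambda_0)$ is injective. Lemma \ref{l:prop}, applied to a thin complex neighbourhood of $\Theta$, shows that $(f_i)$ is $P$-solvable near $\theta^1$.

The family $P$ continues holomorphically to the universal cover of $\mathfrak B\setminus\{Q=0\}$. It is injective at every point above $\theta^1$, because it contains $P^\flat$ as a component. By Lemma \ref{l:prop}, $(f_i)$ is $P$-solvable near each of these points. Consider the original sheet and the one reached by a loop as in \eqref{e:mono}. For $\theta$ near $\theta^1$ we obtain two approximate solutions $v_i$, $v_i'$. Both solve $P^\flat v=(\hat f_i(\theta),0)$ up to a negligible error, so $v_i-v_i'$ is negligible. Thus $C_0v_i$ is within a negligible distance of two different lines, and it is negligible itself.

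We have shown that $(f_i)$ is $(P,C_0)$-solvable near $\theta^1$. We apply Lemma \ref{l:prop} along $\Theta$ once more. It gives $(P,C_0)$-solvability near $\theta+2\pi k$, for every $k$ and every $\theta$ as in (1). This is the same as $(P,C_k)$-solvability near $\theta$. The approximate solutions for different $k$ differ negligibly, since $P$ is injective there. This proves (1).

By (1), $(f_i)$ is $A_\alpha$-solvable on a real open subset of the projection of $U_\alpha$. The operator $A_\alpha(\theta,\lambda_0)$ is injective on the whole projection, by \eqref{e:est}. So (2) follows from Lemma \ref{l:prop}.
\end{proof}

For constant sequences, negligible means zero. This gives the exact statement.

\begin{cor}\label{c:rellich}
Suppose that $(\hat f(\theta),0)\in\ran P(\theta,\lambda_0)$ for all $\theta$ in a nonempty open subset of $\Theta$ on which $P(\theta,\lambda_0)$ is injective. Then there is a function $v_0$ on $X$, supported in $\cD(R_2)$, with $(\Delta-\lambda_0)v_0=f$.
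\end{cor}

\begin{proof}
Fix $\theta$ in this set, and let $v$ be the solution of $Pv=(\hat f(\theta),0)$. The boundary conditions allow us to extend $v$ to $X$. By Proposition \ref{p:rellich}(1), $C_kv=0$ for all $k$, so $v$ vanishes in $\mathfrak a$. The complement of the disjoint sets $\cD(R_2)+j$ in $X$ is connected, as one sees by moving vertically upwards in $\cP$. On this complement $v$ solves the homogeneous equation, so it vanishes there. We take for $v_0$ the restriction of $v$ to $\cD(R_2)$.
\end{proof}

\section{The positions of the defects}\label{s:rand}

Let $H_N=(2\pi/N)\bZ^d\cap[-\pi,\pi)^d$, which we identify with the dual group of $(\bZ/N)^d$. Distances in $(\bZ/N)^d$ are taken in the maximum norm.

\begin{prop}\label{p:random}
There is an integer $b$ such that the following holds for all large integers $D$ and $N=(3D)^b$. There are a nonempty set $\Xi\subset(\bZ/N)^d$, whose points are at mutual distances greater than $D$, and a number $\rho\asymp D^{-d}$. For each $\chi$ and each $\lambda\in[0,\Lambda]$ there is a set $Z\subset H_N$ such that:
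\begin{enumerate}
\item $|\delta_\alpha(\theta,\lambda)|\ge1/N$ whenever $\theta\in H_N\setminus Z$ and $(\theta,\lambda)\in U_\alpha$;
\item every function $h$ on $(\bZ/N)^d$ with values in a Hilbert space, whose Fourier transform is supported in $Z$, satisfies
\[
\frac\rho2\sum_j\|h(j)\|^2\le\sum_{p\in\Xi}\|h(p)\|^2\le2\rho\sum_j\|h(j)\|^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Divide $[0,\Lambda]$ into $O(N)$ intervals $I$ of length at most $1/N$. For each $\chi$ and $I$, let $Z$ consist of $0$ and of those $\theta\in H_N$ for which $|\delta_\alpha(\theta,\lambda)|<1/N$ for some $\alpha$ and some $\lambda\in I$ with $(\theta,\lambda)\in U_\alpha$. Then (1) holds. The functions $\delta_\alpha$ are Lipschitz. So the cubes of side $2\pi/N$ about these points lie in sets $\{|\delta_\alpha(\cdot,\lambda')|\lesssim1/N\}$, with one value $\lambda'$ for each $\alpha$. By Proposition \ref{p:atlas}, $|Z|\le N^{d-\tau}$ for a fixed $\tau>0$ and all large $N$.

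Mark the points of $(\bZ/N)^d$ independently with probability $D^{-d}$. Let $\Xi$ be the set of marked points which have no other marked point within distance $D$. Each point belongs to $\Xi$ with the same probability $\rho\asymp D^{-d}$.

Put $e_j=N^{-d/2}(e^{-ij\cdot\theta})_{\theta\in Z}$. Then $\sum_je_je_j^*=1$ and $|e_j|^2\le N^{-\tau}$. Property (2) follows once the matrix
\[
T=\sum_j(1_{j\in\Xi}-\rho)\,e_je_j^*
\]
has norm at most $\rho/2$. Split the sum into the $(3D)^d$ residue classes modulo $3D$. Within one class the terms are independent and have mean zero.

We use the matrix Hoeffding inequality \cite[Theorem 1.3]{T}. If $T_j$ are independent Hermitian $q\times q$ matrices with mean zero, and $T_j^2\le E_j^2$ for fixed Hermitian matrices $E_j$, then
\[
\operatorname{Prob}\Big(\big\|\sum T_j\big\|\ge t\Big)\le2q\exp\Big(-\frac{t^2}{8\|\sum E_j^2\|}\Big).
\]
We take $E_j=e_je_j^*$, so that $\|\sum E_j^2\|\le N^{-\tau}$, and $t=N^{-\tau/4}$. There are only polynomially many classes and sets $Z$. With probability tending to one, we therefore have $\|T\|\le(3D)^dN^{-\tau/4}$ for all the sets $Z$. This is at most $\rho/2$ if $b\tau>8d$ and $D$ is large. Finally $\Xi$ is nonempty, by (2) applied to a constant function.
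\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Take $N$ and $\Xi$ from Proposition \ref{p:random}. We claim that $M_N(\Xi)$ has no cusp form with eigenvalue in $[0,\Lambda]$ when $D$ is large. Since the volumes tend to infinity, this proves Theorem \ref{t:main}.

Suppose that the claim fails along a sequence $D_i\to\infty$. After passing to a subsequence, we have one character $\chi$ and real cusp forms $u=u_i$ on $X_{N_i}(\Xi_i)$, with eigenvalues $\lambda_i\to\lambda_0$. We mostly omit the index $i$. We write $\mathsf n$ for negligible quantities, in the sense of Section \ref{s:rel}.

Let $\tilde u$ be the product of $u$ with the translates of $\psi$ by the points of $\Xi$. It vanishes near the defects and in all cusps which meet them. So we may regard it as a function on $X_N$, with zero constant terms in all cusps. It satisfies
\[
(\Delta-\lambda)\tilde u=f=\sum_{p\in\Xi}f_p(\cdot-p),\qquad
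f_p=[\Delta,\psi]\big(u(\cdot+p)\big),
\]
where each $f_p$ is supported in $\cC$. Put
\[
\mathfrak m=\sum_{p\in\Xi}\|u\|^2_{K+p},
\]
and normalize $u$ by $\|\tilde u\|^2+\mathfrak m=1$. Here and below, norms of functions on $X_N$ are $L^2$ norms over $X^Y/N\bZ^d$. Interior elliptic estimates give
\begin{equation}\label{e:f}
\|f\|^2=\sum_p\|f_p\|^2\lesssim\mathfrak m\le1 .
\end{equation}
For $\theta\in H_N$ put $\tilde u(\theta)=\sum_{j\in(\bZ/N)^d}e^{-ij\cdot\theta}\tilde u(\cdot+j)$, and define $f(\theta)$ in the same way. Then
\begin{equation}\label{e:floq}
P(\theta,\lambda)\tilde u(\theta)=(f(\theta),0),\qquad
f(\theta)=\sum_{p\in\Xi}e^{-ip\cdot\theta}\hat f_p(\theta),
\end{equation}
for $\theta\ne0$. The same equation holds with $P^\flat$ for $\theta\in H_N\cap\mathfrak B$, including $\theta=0$.

\medskip
\textbf{Separation of the defects.}\ Choose a small real ball $V\subset(-\pi,\pi)^d\setminus\{0\}$ on whose closure $P(\theta,\lambda_0)$ is injective. Let $\eta\in C_c^\infty(V)$ be equal to $1$ on a smaller ball $V_0$. Let $\ell$ be one of the functionals in the proof of Lemma \ref{l:prop}, and put
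\[
g_p(\theta)=\eta(\theta)\,\ell(\theta,\lambda)(\hat f_p(\theta),0)=\sum_{j\in\bZ^d}a_p(j)e^{-ij\cdot\theta}.
\]
By \eqref{e:f}, $|a_p(j)|\le C_a(1+|j|)^{-a}$ for every $a$, uniformly in $p$ and $i$. By \eqref{e:floq}, $\sum_pe^{-ip\cdot\theta}g_p(\theta)=0$ on $H_N$. This means that
\[
\sum_{p'\in\Xi}\ \sum_{l\in\bZ^d}a_{p'}(j+p-p'+Nl)=0\qquad\text{for all }j\in\bZ^d,\ p\in\Xi .
\]
If $|j|\le D/2$, every term other than $a_p(j)$ has an argument of size at least $D/2$. Since $N$ is a fixed power of $3D$, it follows that $g_p$ is negligible, uniformly in $p$ and $\theta$. Thus
\begin{equation}\label{e:solv}
(f_{p_i})\ \text{ is $P$-solvable on $V_0$, for every choice of points }p_i\in\Xi_i .
\end{equation}

\medskip
\textbf{Decomposition of the cusp form.}\ Let $Z$ be the set given by Proposition \ref{p:random} for $\chi$ and $\lambda_i$. Let $\theta\in H_N$ and $(\theta,\lambda_i)\in U_\alpha$. For large $i$, the box $U_\alpha$ meets $\{\lambda=\lambda_0\}$. By \eqref{e:solv} and Proposition \ref{p:rellich}(2), there are functions $v_p$ with $A_\alpha v_p=(\hat f_p(\theta),0)+\mathsf n$. The error is uniform in $p$, because \eqref{e:solv} applies to the worst choice of $p_i$. The sum $v=\sum_pe^{-ip\cdot\theta}v_p$ satisfies
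\[
A_\alpha v=(f(\theta),0)+\mathsf n .
\]
The first estimate in \eqref{e:est} gives $\|v\|\lesssim\|f(\theta)\|+\mathsf n$. By \eqref{e:floq}, $P_\alpha(\tilde u(\theta)-v)$ is negligible. If $\theta\notin Z$, the third estimate in \eqref{e:est} loses only a factor $N$, so $\tilde u(\theta)-v$ is negligible as well. We conclude that
\[
\|\tilde u(\theta)\|\lesssim\|f(\theta)\|+\mathsf n\qquad\text{for }\theta\in H_N\setminus Z .
\]
Note that the constant is uniform, although $P_\alpha$ may be close to having a kernel at $\theta$.

Write $\tilde u=h+g$, where $h$ collects the Floquet components with $\theta\in Z$. By Parseval's identity, \eqref{e:f} and the second estimate in \eqref{e:est}, we obtain
\begin{equation}\label{e:hg}
\|g\|^2\lesssim\mathfrak m+\mathsf n,\qquad
\|h\|^2\lesssim\sum_{j\in(\bZ/N)^d}\|h\|^2_{O+j}+\mathfrak m .
\end{equation}

\medskip
\textbf{Choice of one defect.}\ Apply Proposition \ref{p:random}(2) to the function $j\mapsto h(\cdot+j)|_O$. Since $h=u-g$ on $O+p\subset K+p$, the lower bound and \eqref{e:hg} give
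\[
\rho\|h\|^2\lesssim\sum_{p\in\Xi}\|h\|^2_{O+p}+\mathfrak m\lesssim\mathfrak m+\mathsf n .
\]
The normalization of $u$ now shows that $\mathfrak m\gtrsim\rho$. Hence the negligible terms can be absorbed, and $\rho\|h\|^2+\|g\|^2\lesssim\mathfrak m$.

Let $E=K'\setminus K$. It is relatively compact in $X^Y$, and $u=\tilde u$ on $E+p$ for large $D$. The upper bound in Proposition \ref{p:random}(2) gives
\[
\sum_{p\in\Xi}\|u\|^2_{K'+p}\lesssim\mathfrak m+\rho\|h\|^2+\|g\|^2\lesssim\mathfrak m .
\]
Comparing this with the definition of $\mathfrak m$, we find a point $p=p_i\in\Xi$ such that
\begin{equation}\label{e:double}
\|u\|^2_{K'+p}+\frac{\mathfrak m}{|\Xi|}\lesssim\|u\|^2_{K+p} .
\end{equation}
In particular $\|u\|^2_{K+p}\gtrsim N^{-2d}$.

\medskip
\textbf{Passage to the limit.}\ Divide $u(\cdot+p)$ by $\|u\|_{K+p}$. By \eqref{e:double} and elliptic regularity, a subsequence converges smoothly on compact subsets of the interior of $K'\subset X^+$. The limit is a real solution $u_\infty$ of $\Delta u_\infty=\lambda_0u_\infty$. In the cusps contained in $K$ the functions have zero constant terms, so their Bessel expansions show that they decay uniformly. Hence no mass is lost, $\|u_\infty\|_K=1$, and $u_\infty$ has zero constant terms in these cusps.

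We have divided by a quantity which is at least a fixed power of $1/N$, so the errors in \eqref{e:solv} remain negligible. Therefore the source $f_\infty=[\Delta,\psi]u_\infty$ satisfies the hypothesis of Corollary \ref{c:rellich} on $V_0$. Let $v_0$ be the function which it provides.

The function $\psi u_\infty-v_0$ solves the homogeneous equation on the interior of $\cD(R_3)$, regarded as a part of $X$, in which $F$ is a mirror. It agrees with $u_\infty$ outside $\cD(R_2)$. By analyticity, the two functions agree on all of $\cD(R_3)$. Consequently $u_\infty$ is even or odd across $F$, according to the sign of $\chi(\omega(r))$, although $F$ is not a mirror of $X^+$.

It follows that $u_\infty|_B$ defines a smooth eigenfunction on the orbifold $\G_B\backslash\bH^n$. Let $U$ be its lift to $\bH^n$. Then $U^2$ is invariant under $\G_B$. We place the copy of $B$ on the side of $\Pi$ opposite to $\cP$. By analytic continuation across $F$, the function $U$ agrees with $u_\infty$ on $\cD(R_3)\cup K_0$. Since $K_0$ contains an open piece of the mirror $F_1$, the function $U^2$ is also invariant under the reflection $r_1$ in $F_1$.

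The stabilizer of $U^2$ is a closed group of isometries containing the lattice $\G_B$. If it were discrete, it would contain $\G_B$ with finite index, and $r_1$ would commensurate $\G_B$. This is excluded by Proposition \ref{p:piece}(3). So its Lie algebra is nonzero. This Lie algebra is normalized by $\G_B$, and by the Borel density theorem it is all of $\mathfrak{so}(n,1)$. Thus $U$ is constant. Its constant term vanishes in the cusp of Proposition \ref{p:piece}(2), so $U=0$. This contradicts $\|u_\infty\|_K=1$, and the proof of Theorem \ref{t:main} is complete. \qed

\begin{rem}
The polytope was used to produce a $\bZ^d$-periodic orbifold with exactly one unwrapped cusp, together with a manifold cover whose group is an elementary abelian $2$-group. Having one unwrapped cusp is what makes $P^\flat$ single valued near $\theta=0$. Apart from this, Sections \ref{s:floq}--\ref{s:proof} use only that $n\ge3$. We do not know whether such an orbifold exists in every dimension.
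\end{rem}

\end{document}
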